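# Smoothing Circle-Invariant Special Lagrangian Cones in $\mathbb C^3$ and the Conifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which $U(1)$-invariant special Lagrangian torus cones, in $\mathbb C^3$ or in the conifold, are asymptotic cones of smooth embedded invariant special Lagrangian 3-folds in $\mathbb C^3$, the deformed conifold or the resolved conifold. The answer is a congruence condition on the rotation number of the cone. For a given circle it holds for all but finitely many cones. The exceptions include infinitely many cones in $\mathbb C^3$ with no embedded smoothing of rate $\le 0$, invariant or not. A cone with an invariant smoothing in the deformed conifold has one in each small resolution, but the converse is false.

## 1. Introduction

Harvey and Lawson [HL] found a special Lagrangian cone over a flat torus in $\mathbb C^3$, together with smooth special Lagrangians converging to it. Many other cones are now known. Those invariant under a circle were described by Castro and Urbano [CU], Haskins [H1] and Joyce [J1], and Haskins and Kapouleas [HK] constructed links of higher genus. For recent constructions of singular special Lagrangians see [DG, Ye].

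Much less is known about smoothing these cones. Every area-minimizing hypercone with an isolated singularity is the asymptotic cone of a smooth minimizer [HS]. Following a question of Schoen, Haskins and Pacini [HP] posed the corresponding problem for special Lagrangian cones. They found obstructions in dimensions six and higher, and showed that in dimension three the analogous problem for immersed Lagrangians of Maslov class zero is always solvable. Imagi [Im] classified the smoothings of the Harvey–Lawson cone. In the conifold, Anciaux [An], Ionel and Min-Oo [IM1, IM2], Hashimoto and Sakai [HaS], and Karigiannis and Min-Oo [KM] gave examples using large symmetry groups or conormal bundles. All the smoothings of a single torus cone that we know from the literature are explicit and apply to special cones.

In this paper we solve the smoothing problem in the presence of a circle symmetry. The circle has coprime weights $p>q\ge0$, and an invariant cone has a rational rotation number $k/m$. Our main result, Theorem 6.1, says that the cone has an embedded invariant smoothing in $\mathbb C^3$, or in the deformed conifold, if and only if
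$$k=k_1+k_2,\qquad 0\le k_1\le mp,\quad 0\le k_2\le mq,\qquad k_1\equiv 0,\pm1 \pmod p,\quad k_2\equiv0,\pm1\pmod q .$$
This holds whenever $m\ge p-1$. When it fails, the cone can still be filled by a special Lagrangian that is singular along finitely many circles. The failures give, to our knowledge, the first obstruction in dimension three to the "smoothing problem with decay" of [HP].

Smoothings are the local models needed to carry a special Lagrangian through a singularity [J4, Ch]. Ionel and Min-Oo asked at the end of [IM1] what happens to their examples under the conifold transition, and found in [IM2] the same asymptotic cones on both sides. For circle-invariant cones we show that the two sides differ. One of the small resolutions admits strictly more invariant smoothings than the deformed conifold.

We start from Joyce's observation [J3] that circle-invariant special Lagrangians are pseudoholomorphic curves in a symplectic quotient, and that graphical ones satisfy a scalar equation. We write our curves as branched multi-sections of the $T^2$-invariant fibration of [HL] or [IM1], and solve the scalar equation on a branched cover of the plane. Monotonicity of the rotation number forces the solution to approach the prescribed cone. We also use Talenti's level set argument [Ta], and a count of zeros in the spirit of Hofer, Lizan and Sikorav [HLS].

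Section 2 recalls the definitions and known examples, and section 3 describes the ambient spaces. In section 4 we carry out the reduction, and in section 5 we describe the cones. The main theorem is stated and proved in section 6. The last section lists some open questions.

## 2. Special Lagrangian Geometry

### 2.1 Basic Definitions

A 3-fold $L$ in a Calabi–Yau 3-fold $(X,\omega,\Omega)$ is *special Lagrangian* if $\omega|_L=0$ and $\operatorname{Im}\Omega|_L=0$. It is then calibrated by $\operatorname{Re}\Omega$, and hence minimal.

**Definition 2.1.** Let $X$ be asymptotic to a Calabi–Yau cone $X_0$ with radius function $r$, and let $C\subset X_0$ be a special Lagrangian cone with smooth link. A *smoothing* of $C$ in $X$ is a properly embedded special Lagrangian which, outside a compact set, is a normal graph over $C$ of size $O(r^{\lambda-1})$, with corresponding bounds on derivatives. The number $\lambda<2$ is the *rate*.

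**Proposition 2.2** ([H2, Proposition B.1]). *Let $C\subset\mathbb C^n$ have connected link. A smoothing of $C$ of rate $\lambda\le0$ is invariant under the identity component of the stabilizer of $C$ in $SU(n)$.*

We use the following standard facts about $J$-holomorphic curves in smooth almost complex 4-manifolds [MS, MW].

* A continuous map that is holomorphic off a point is smooth, and uniform convergence of holomorphic maps implies smooth convergence.
* Two branches either coincide or meet in isolated points of positive index. The index is one exactly at transverse intersections of smooth branches.
* The difference of two branches has a holomorphic leading term.
* A curve that is not a multiple cover has isolated singular points.

We also use the interior and boundary estimates, Harnack inequality and maximum principle for elliptic equations in divergence form [GT].

### 2.2 Known smoothings in $\mathbb C^3$

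**Example 1.** The Harvey–Lawson cone has three families of smoothings, each diffeomorphic to $S^1\times\mathbb R^2$ [HL].

**Example 2.** For any cone $C$, the union $C\cup e^{i\pi/3}C$ bounds an explicit special Lagrangian with two ends [H1, J1]. Joyce's ruled 3-folds [J2] are similar. These constructions fill $C$ alone only when it has an additional symmetry.

**Example 3.** For integers $a_j$ with sum zero, the set $\{(e^{ia_jt}x_j)_j : x\in\mathbb R^3,\ \sum a_jx_j^2=c\}$ is special Lagrangian for a suitable phase [J1]. It is asymptotic to the cone given by $c=0$. In general it is only immersed.

## 3. The conifold and its desingularizations

The *conifold* is $Q_0=\{z_1z_2=z_3z_4\}\subset\mathbb C^4$. Its Calabi–Yau cone metric has potential a multiple of $|z|^{4/3}$ [CO]. The *deformed conifold* is $Q_\epsilon=\{z_1z_2-z_3z_4=\epsilon\}\cong T^*S^3$, for any $\epsilon\in\mathbb C^*$, with the metric of Candelas–de la Ossa and Stenzel [CO, St]. The small resolutions $\hat Q_+$ and $\hat Q_-$ resolve the maps $[z_1:z_4]$ and $[z_1:z_3]$ respectively, and carry the metrics of [CO].

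From now on, either $X=X_0=\mathbb C^3$, or $X_0=Q_0$ and $X$ is one of $Q_\epsilon,\hat Q_\pm$. The phase of $\Omega$ is arbitrary. Let $T\cong T^2$ be the diagonal torus preserving $\Omega$. Outside compact sets, $X$ is $T$-equivariantly diffeomorphic to $X_0$, and the Calabi–Yau structures differ by $O(r^{-\delta})$ with all derivatives, for some $\delta>0$ [CH].

For coprime integers $p>q\ge0$, let $G\subset T$ be the circle acting on the coordinates with weights
$$(p,\,q,\,-p-q)\ \text{ on }\mathbb C^3,\qquad (p,\,-p,\,q,\,-q)\ \text{ on the conifold}.$$

*Remark:* Every circle in $SU(3)$ or $SO(4)$ has this form after a symmetry of $X_0$, except for the circle with $p=q=1$. The centralizer of that circle is transitive on the reduced link, so its invariant cones are all congruent to $T$-invariant ones. These are smoothed in [HL, IM1, IM2].

## 4. Moment Maps and Special Lagrangians with Circle Symmetry

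Let $\xi$ generate $G$, and complete it to a basis $\xi,Y$ of the lattice of $T$. Define $\nu$, $\mu$ and $w=x+iy$ by
$$d\nu=\iota_\xi\omega,\qquad d\mu=\iota_Y\omega,\qquad dw=\Omega(\xi,Y,\cdot).$$
Thus $w$ is a constant multiple of $z_1z_2z_3$ on $\mathbb C^3$, and of $z_1z_2$ on the conifold.

The map $(\nu,\mu,w)$ identifies $X/T$ with $\mathbb R^4$ (compare [Gr, IM2]). Indeed, a general fibre of $w$ is a $(\mathbb C^*)^2$-orbit on which $(\nu,\mu)$ is a proper moment map. A special fibre is a union of toric surfaces whose moment polygons tile the plane.

A connected $G$-invariant Lagrangian lies in a level set $\nu=a$. Suppose that $G$ has no fixed point on this level. Then $N=\nu^{-1}(a)/G$ is an orbifold, and $(\mu,x,y)$ identifies $N/Y$ with $\mathbb R^3$.

The circle generated by $Y$ acts freely on $N$ except at finitely many points $P_l$, which we call *monopoles*. They are the orbits with a circle as stabilizer in $T$. Near $P_l$ the space $N$ is $\mathbb C^2/\mathbb Z_{p_l}$, where the *charge* $p_l$ is the order of the stabilizer in $G$. Reading off the weights of $G$ on the one-dimensional orbits gives the following possibilities, depending on $a$. Zero charges are to be omitted.

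| $X$ | charges |
|---|---|
| $\mathbb C^3$ or $\hat Q_+$ | $(p,q)$ or $(p+q)$ |
| $Q_\epsilon$ | $(p,q)$ |
| $\hat Q_-$ | $(p,q)$ or $(q,\,p-q,\,q)$ |

Let $\eta$ be the connection form dual to $Y$, and put $V=|Y|^{-2}$ on $N$. The reduced forms are
$$\omega_N=\eta\wedge d\mu+W\,dx\wedge dy,\qquad \Omega_N=\iota_\xi\Omega=(\eta+iV\,d\mu)\wedge dw ,$$
where $V/W$ is a constant multiple of $|\xi|^2$. Since these forms are closed,
$$d\eta=V_x\,d\mu\wedge dy+V_y\,dx\wedge d\mu+W_\mu\,dy\wedge dx. \tag{1}$$
Near $P_l$ we have $V=O(\rho^{-1})$ and $V_x=O(\rho^{-2})$, where $\rho$ is the distance to $P_l$ in $\mathbb R^3$. The outward flux of (1) through a small sphere about $P_l$ is $-2\pi p_l$.

The planes on which $\omega_N$ and $\operatorname{Im}\Omega_N$ vanish are the complex lines of an orthogonal almost complex structure $J$. Hence invariant special Lagrangians in the level $\nu=a$ correspond to $J$-holomorphic curves in $N$. The fibres of
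$$\pi=(\mu,y):N\to\mathbb R^2$$
are such curves; they are the $T$-invariant examples. We write $\zeta=(\mu,y)$ and $\zeta_l=\pi(P_l)$, and we regard $x$ as height.

On the level $\nu=0$ of $X_0$, the corresponding functions $V_0,W_0$ are homogeneous of degrees $-2,-4$ under $(\mu,w)\mapsto(t^2\mu,t^3w)$. Both $V$ and $W$ are determined by the metric on the $T$-orbits. Therefore
$$V=V_0\,(1+O(r^{-\delta})),\qquad W=W_0\,(1+O(r^{-\delta})) \tag{2}$$
for some $\delta>0$, with all derivatives. If $q>0$ this holds in all directions. If $q=0$ it holds outside any dilation-invariant neighbourhood of the $\mu$-axis.

Define
$$M=\begin{pmatrix}W&0\\0&V\end{pmatrix},\qquad b(\zeta,x)=\int_x^\infty (W_\mu,V_y)\,dx',\qquad E[x]=M(\zeta,x)\nabla x-b(\zeta,x),$$
where $\nabla$ is the gradient in $\zeta$. Equation (1) gives $\operatorname{div}_\zeta b=V_x$. It also shows that, off the downward rays from the monopoles, there is an angle coordinate $\theta$ with $\eta=d\theta+b^\mu dy-b^y d\mu$. Restricting $\omega_N$ and $\operatorname{Im}\Omega_N$ to a graph, we obtain the following.

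**Proposition 4.1.** *A local section $(x(\zeta),\theta(\zeta))$ of $\pi$ is $J$-holomorphic if and only if $d\theta=*E[x]$. In particular*
$$\operatorname{div}E[x]=0, \tag{3}$$
*and the period of $\theta$ along a loop is the flux of $E[x]$ through it. The area element given by $\operatorname{Re}\Omega_N$ is $(V+M\nabla x\cdot\nabla x)\,d\mu\,dy$, and the induced conformal structure is that of $M^{-1}$.*

In the chart $\mathbb C^2$ at $P_l$, the fibre of $\pi$ consists of two transverse $J$-holomorphic discs $D_+$ and $D_-$, lying above and below $P_l$. They are the stable and unstable manifolds of the Hamiltonian flow of $y$.

**Lemma 4.2.** *Let $f$ be a $J$-holomorphic disc such that $\pi\circ f$ has local degree $e$ at $0$ and $\pi(f(0))=\zeta_l$. Let $2\pi j$ be the flux of $E[x]$ out of $0$.*

1. *If $f(0)$ is above $P_l$ then $j=0$. If it is below, then $j=ep_l$.*
2. *Suppose $f(0)=P_l$, and let $n_\pm\ge1$ be the intersection numbers of $D_\pm$ with the lift of $\sigma\mapsto f(\sigma^{p_l})$. Then $j=n_-$ and $n_++n_-=ep_l$.*
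3. *Take two discs as in 2, with $e=1$ and the same $j$, and view them as sections. In a suitable angle coordinate, the difference of their angles has a limit at $\zeta_l$, and its variation along small circles tends to zero.*

*Proof:* Part 1 follows from the flux of (1) at $P_l$. A loop off the fibre is determined in homology by its linking numbers with $D_\pm$, so part 2 follows from part 1.

For part 3, choose coordinates $(v_1,v_2)$ in which $D_\pm$ are the axes and the stabilizer acts with weights $(1,-1)$. Then $\zeta-\zeta_l=\Lambda(v_1v_2)+O(|v_1v_2||v|)$ for a real linear isomorphism $\Lambda$. Along either lift, $v_1=c\sigma^n+O(|\sigma|^{n+1})$ with $c\ne0$ and the same $n$, and likewise for $v_2$. So on both discs the angle coordinate $p_l\arg v_1$ equals $n\arg\Lambda^{-1}(\zeta-\zeta_l)+\text{const}+o(1)$, in $C^1$ along small circles. $\Box$

## 5. Cohomogeneity One Special Lagrangian Cones

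These cones are known; see [CU, H1, J1] for $\mathbb C^3$. In the conifold they correspond to the invariant minimal tori in $S^3$ of Otsuki [Ot] and Hsiang–Lawson [HsL]. We need them in the coordinates of section 4.

On $\mathbb C^3$ put $Z_j=z_j$. On the conifold put $z=(Z_1Z_3,Z_2Z_4,Z_1Z_4,Z_2Z_3)$, with $|Z_1|^2+|Z_2|^2=|Z_3|^2+|Z_4|^2$. In both cases $w$ is a multiple of $\prod Z_j$, and the contact form on the link is a multiple of $\sum|Z_j|^2\,d\arg Z_j$.

On $\{\nu=0,\ r=1\}$ the numbers $|Z_j|^2$ are proportional to $1+\lambda_ju$, where $u$ is a constant multiple of $\mu$ and
$$\lambda=\tfrac13(p+2q,\,-2p-q,\,p-q)\qquad\text{or}\qquad\lambda=\tfrac12(q-p,\,p-q,\,p+q,\,-p-q).$$
We rescale $r$ by a constant so that on this set
$$|w|^2=Q(u):=\prod_j(1+\lambda_ju).$$
Since $\sum\lambda_j=0$, the log-concave function $Q$ has its maximum $1$ at $u=0$.

Put $\varphi=\arg w$ and $\psi=\sum\lambda_j\arg Z_j$. Up to a multiple of $\varphi$, the angle $\psi$ is the argument of $z_1^qz_2^{-p}$ on $\mathbb C^3$ and of $z_1^qz_3^{-p}$ on the conifold. So $\psi$ is $G$-invariant and $d\psi(Y)=\pm1$. The contact form is a multiple of $d\varphi+u\,d\psi$.

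Invariant cones lie in $\nu=0$, and are tangent to the complex lines spanned by $\partial_r$ and $J\partial_r$. The function
$$A=x/r^3\in[-1,1]$$
is constant along these lines. Indeed, $dx(J\partial_r)=\operatorname{Re}\Omega_N(Y,J\partial_r)$ is a multiple of $\langle Y,\partial_r\rangle=0$.

The values $A=\pm1$ give the $T$-invariant cones. For $|c|<1$ the surface $A=c$ is a graph $x=x_c(\zeta)$ over $\zeta\neq0$, increasing in $c$, and $x_c$ solves (3) on the cone. When $q=0$ we exclude $c=0$, because that surface meets the fixed points of $G$, which a torus link cannot do. Let $2\pi\kappa(c)$ be the flux of $E[x_c]$ around the origin. It is a smooth function of $c$.

**Proposition 5.1.** *We have $\kappa'>0$ on $(0,1)$, and also at $0$ if $q>0$. Moreover*
$$\kappa(0^+)=\frac{p+q}2,\qquad \kappa(1^-)=\sqrt{\frac{p^2+pq+q^2}3}\ \text{ in }\mathbb C^3,\qquad \kappa(1^-)=\sqrt{\frac{p^2+q^2}2}\ \text{ in }Q_0 .$$

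*Proof:* Let $c>0$. The angles $\theta$ and $\pm\psi$ differ by a function on the half-space $x>0$. So $2\pi\kappa$ is, up to sign, the change of $\psi$ during one turn around the curve $\sqrt{Q}\cos\varphi=c$. Along the link, $d\psi=-d\varphi/u$. Let $u_-<0<u_+$ be the roots of $P=Q-c^2$ nearest to $0$. Then
$$2\pi\kappa(c)=c\int_{u_-}^{u_+}\frac{-Q'}{uQ}\,\frac{du}{\sqrt P}.$$
The integrand is positive. The overall sign is correct because, as $c\to1$, the flux of $b$ tends to zero while that of $M\nabla x_c$ is positive.

As $c\to1$, the expansion $Q=1-|\lambda|^2u^2/2+\cdots$ gives $\kappa\to|\lambda|/\sqrt2$. As $c\to0$, the angle $\varphi$ changes by $\pi$ near each end of the interval, so $\kappa\to(\max\lambda_j-\min\lambda_j)/2$. These are the stated limits.

Now write the integral as half of a contour integral around $[u_-,u_+]$. Differentiating in $c$ and integrating by parts gives
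$$2\pi\kappa'=\frac12\oint\frac{-Q'}{u}\,P^{-3/2}\,du=\oint\frac{du}{u^2\sqrt P}.$$
The remaining roots of $P$, one or two in number, are real. Let $\mathcal R$ be the union of the one or two rays beyond them, where $P>0$. On the upper side of $\mathcal R$, the branch of $\sqrt P$ has the sign opposite to its sign on the upper side of $[u_-,u_+]$. Deforming the contour onto $\mathcal R$ gives
$$\kappa'(c)=\frac1\pi\int_{\mathcal R}\frac{du}{u^2\sqrt{|P|}}>0 .$$
If $q>0$, this has a positive limit as $c\to0$. $\Box$

Replacing $\Omega$ by $-\Omega$ changes the sign of $A$ and leaves the special Lagrangians unchanged. So we may assume that $A$ takes a value $A_*\ge0$ on our cone. The cone closes up exactly when $\kappa(A_*)$ is rational.

**Definition 5.2.** The cone has *type* $(k,m)$ if $\kappa(A_*)=k/m$ in lowest terms.

By Proposition 5.1, the type determines $A_*$, and hence determines the cone up to the action of $T$. The link is an embedded torus, and $qm<k<pm$.

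## 6. Cohomogeneity Two Special Lagrangian Submanifolds

### 6.1 The smoothing theorem

We call $(k,m)$ *admissible* for the charges $(p_l)$ if
$$k=\sum k_l,\qquad 0\le k_l\le mp_l,\qquad k_l\equiv0\text{ or }\pm1\pmod{p_l}.$$
A zero charge contributes $k_l=0$. Splitting a charge into two preserves admissibility, since $(p'+p'')i+e=(p'i+e)+p''i$.

**Theorem 6.1.** *Let $C\subset X_0$ be a $G$-invariant special Lagrangian cone with torus link which is not $T$-invariant, and let $(k,m)$ be its type.*

*(a) There is a $G$-invariant special Lagrangian cycle in $X$ which is asymptotic to $C$ and is an embedded submanifold outside finitely many circles.*

*(b) If $X$ is $\mathbb C^3$, $Q_\epsilon$ or $\hat Q_+$, then $C$ has a $G$-invariant smoothing in $X$ if and only if $(k,m)$ is admissible for $(p,q)$. If $X=\hat Q_-$, it has one if and only if $(k,m)$ is admissible for $(q,p-q,q)$.*

**Corollary 6.2.**

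1. *If $m\ge p-1$, then $C$ has a smoothing in $X$. So for each circle all but finitely many types are smoothable, and for $q=0$ all types are.*
2. *For every odd $p\ge5$, the cone in $\mathbb C^3$ with $q=1$ and type $(\frac{p+1}2,1)$ has no smoothing of rate $\le0$.*
3. *A cone with an invariant smoothing in $Q_\epsilon$ has one in $\hat Q_+$ and in $\hat Q_-$. The cone in $Q_0$ with $(p,q)=(8,3)$ and type $(6,1)$ has one in $\hat Q_-$, but none in any $Q_\epsilon$.*

*Proof:* For part 1, choose $0\le j<p$ with $qj\equiv k\pmod p$. Then $j\le m$, and $k=pi+qj$ with $0\le i\le m$, because $qm<k<pm$.

In part 2, the admissible values of $k$ for $m=1$ are $0,1,2,p-1,p,p+1$. Now apply Proposition 2.2.

In part 3, the first claim follows by splitting the charge $p$. The cone in the second claim exists because $5.5<6<\sqrt{36.5}$. We have $6=3+0+3$, but $6$ is not a sum of elements of $\{0,1,7,8\}$ and $\{0,1,2,3\}$. $\Box$

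### 6.2 The Dirichlet problem

Fix a level $a$ on which $G$ has no fixed point and the $\zeta_l$ are distinct. Every list of charges in section 4 occurs for such a level.

By *covering data* we mean the following.

* A connected branched cover $\Sigma\to\mathbb R^2$ of degree $m$ with one end. Its ramification points are simple and do not lie over any $\zeta_l$.
* An integer $0\le j_s\le p_l$ for each point $s$ over each $\zeta_l$, such that $\sum j_s=k$.

The ramification points and the points over the $\zeta_l$ are called *special*. We put $j_s=0$ at ramification points.

A *solution* on a region of $\Sigma$ is a locally bounded function $x$ which satisfies (3) off the special points, has flux $2\pi j_s$ out of each special point $s$, and has locally finite energy $\int M\nabla x\cdot\nabla x$. Near any point, $\theta$ is then defined modulo $2\pi$, up to a constant. We write $f=(x,\theta)$ for the resulting local map to $N$.

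**Lemma 6.3.** *The map $f$ extends $J$-holomorphically over each special point, in the orbifold sense. If $s$ lies over $\zeta_l$ and $j_s\in\{0,p_l\}$, then $f(s)\neq P_l$ and $f$ is an embedding near $s$. If $p_l\ge2$ and $j_s\in\{1,p_l-1\}$, then $f(s)=P_l$ and the corresponding 3-fold is smooth and embedded near this orbit.*

*Proof:* The ratio $V/W$ is bounded above and below on compact subsets of $N$. So a punctured neighbourhood of $s$ is conformally a punctured disc, on which $f$ has finite area and precompact image. Hence there are arbitrarily small loops around $s$ with arbitrarily short images.

The area between two such loops is small. The monotonicity formula for the minimal 3-fold in $X$ then shows that the diameter of the image is small as well. So $f$ extends continuously, and therefore smoothly, after passing to the chart $\mathbb C^2$ if necessary.

The other assertions follow from Lemma 4.2. In the last case $n_+=1$ or $n_-=1$, so the lift is an embedded $\mathbb Z_{p_l}$-invariant disc. $\Box$

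Introduce coordinates on the end of $\Sigma$ by
$$\zeta=(e^{2\tau}\cos\vartheta,\ e^{3\tau}\sin\vartheta),\qquad\vartheta\in\mathbb R/2\pi m\mathbb Z .$$
Let $\Sigma_R$ be the compact region $\tau\le R$, with $R$ so large that it contains the special points.

**Lemma 6.4.** *A solution on $\Sigma_R$ is bounded in terms of $R$ and a bound for its boundary values. A bounded sequence of solutions, for convergent covering data, subconverges in the interior to a solution. The maps $f$ then converge smoothly, after reparametrization and rotation by $Y$.*

*Proof:* Let $c$ be a large regular value, $U_c=\{x>c\}$ and $\Gamma_c=\partial U_c$. Put $\mathcal J(c)=\int_{\Gamma_c}M\nabla x\cdot\nabla x/|\nabla x|$. The divergence theorem gives
$$\mathcal J(c)=-\int_{U_c}V_x(\zeta,c)-2\pi\sum_{s\in U_c}j_s\ \le\ \int_{U_c}|V_x(\zeta,c)| .$$
By (2), on this level we have $V,W\ge c^{-4/3}/K$ and $|V_x|\le Kc^{-5/3}$. Here and below $K$ denotes a constant.

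The isoperimetric inequality $4\pi|U_c|\le|\Gamma_c|^2$ holds on $\Sigma$, as one sees by projecting to the plane with multiplicity. By the Cauchy–Schwarz inequality and the coarea formula,
$$4\pi|U_c|\le|\Gamma_c|^2\le Kc^{-1/3}\,|U_c|\Big(-\frac d{dc}|U_c|\Big).$$
So $U_c$ is empty once $c$ exceeds a definite bound. The sets $\{x<-c\}$ are treated in the same way. For them the point terms are $2\pi(j_s-p_l)\le0$.

Elliptic estimates now give smooth bounds away from the special points. Apply the divergence theorem again, in a fixed small disc about a special point and at any regular level. This bounds the corresponding integral $\mathcal J(c)$ by $K+\int|V_x(\zeta,c)|$. Since $V_x$ is locally integrable on $\mathbb R^3$, integrating in $c$ bounds the energy. So a limit is again a solution.

Finally, $\operatorname{Re}\Omega_N$ is exact over a small disc in the base. So the area of $f$ on a small disc is a boundary integral, and it converges. Small discs therefore have uniformly small area and, by monotonicity, uniformly small diameter. The conformal structures are uniformly quasiconformal, so the maps converge uniformly in normalized conformal parameters, and hence smoothly. $\Box$

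On the end we often use $A=x/r^3$ as the unknown, where $r$ is the function of $(\mu,x,y)$ from section 5. An *entire solution* is a solution on all of $\Sigma$ with $A\to A_*$ uniformly at infinity. By elliptic estimates the convergence is then smooth.

**Lemma 6.5.** *Let $x,x'$ be solutions on a connected region $D$ with smooth boundary, and let $v=x-x'$. Suppose that $D$ is compact, or that $D$ contains the end and $A,A'\to A_*$.*

1. *If $\partial D\neq\emptyset$ and $v\le0$ on $\partial D$, then $v\le0$.*
2. *If $D=\Sigma$, then $v$ does not change sign.*
3. *If $D$ is an annulus, with $v>0$ on one boundary circle and $v<0$ on the other, then $E[x]-E[x']$ has positive outward flux through the first circle.*

*In parts 1 and 2, either $v\equiv0$ or $v$ has no interior zero off the special points.*

*Proof:* Write $F=E[x]-E[x']=M\nabla v+\beta v$, where $\beta$ is locally bounded off the special points. By Kato's inequality, $\operatorname{div}(1_{\{v>0\}}F)$ is a nonnegative measure. If it vanishes, then $v^+$ solves the same linear equation as $v$. Harnack's inequality then gives $v^+\equiv0$ or $v>0$ off the special points.

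The mass of this measure is the outward flux of $1_{\{v>0\}}F$ through $\partial D$, provided that infinity and the special points contribute nothing. Infinity contributes nothing because $A-A'\to0$ in $C^1$.

On a small circle about a special point, the flux is a sum of increments of $\theta-\theta'$ along arcs at whose ends $x=x'$. It is therefore independent of the choice of angle coordinate. It tends to zero by the smoothness of $f$ and $f'$, or by part 3 of Lemma 4.2.

All three statements follow. In part 1, the alternative $v>0$ is excluded by Hopf's lemma, because $F$ has zero total flux through $\partial D$. $\Box$

**Proposition 6.6.** *For any smooth boundary values there is a unique solution on $\Sigma_R$. It depends continuously on the boundary values.*

*Proof:* Remove a disc of radius $\rho$ about each special point. We look for $x$ which is constant on each new boundary circle, with flux $2\pi j_s$ through it.

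Cut off the coefficients where $|x|$ is very large. With $x$ frozen in the coefficients, the problem is linear and is solved by the Lax–Milgram theorem. Schauder's fixed point theorem then solves the cut-off problem.

The estimates of Lemma 6.4 apply, uniformly in $\rho$, if we fill each hole by its boundary constant. They involve only the coefficients at the level $c$ under consideration, so the cut-off is never reached. Now let $\rho\to0$. Uniqueness follows from Lemma 6.5, and continuity from uniqueness and compactness. $\Box$

### 6.3 Asymptotic Behaviour

Choose $\varepsilon>0$ so that $\kappa'>0$ on $I=[A_*-4\varepsilon,A_*+4\varepsilon]\subset(-1,1)$. If $q=0$, we also require $I\subset(0,1)$. Let $\hat A$ be the truncation of $A$ to $I$.

By (2), for $A\in I$ equation (3) takes the form
$$\operatorname{div}\big(\mathbf a(\tau,\vartheta,A)\nabla A+\mathbf b(\tau,\vartheta,A)\big)=0$$
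on the cylinder. The coefficients converge at the rate $e^{-\delta\tau}$ to limits independent of $\tau$. Each constant $c\in I$ solves the limit equation, with flux $2\pi m\kappa(c)$.

Modify the functions $x_c$, $c\in I$, on a compact subset of the plane so that they form a smooth increasing family passing above the monopoles. Then $\operatorname{div}E[x_c]$ is smooth, and is $O(e^{-\delta\tau})$ on the cylinder. Along the level set $\{x=x_c\}$ we have
$$E[x]-E[x_c]=M\nabla(x-x_c). \tag{4}$$
So the flux of this field across the level set has a definite sign. We now write $\mathcal J(c)$ for its absolute value.

Suppose that all special points lie in $\tau<\tau_0$. By a *circle* we mean a curve $\tau=\text{const}\ge\tau_0$. Take $\tau_0$ larger than a threshold that is independent of the covering data.

**Lemma 6.7.** *Let $x$ be the solution on $\Sigma_R$ whose boundary value is $A=\sigma$, with $|\sigma-A_*|\le3\varepsilon$.*

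1. *We have $\int_{\tau\ge\tau_0}|\nabla\hat A|^2\le K$, independently of $R$, $\sigma$, $\tau_0$ and the covering data.*
2. *If $c\in I$ and $c\ge A_*+\varepsilon$, it cannot happen that $A<c$ on one circle and $A>c$ on a later one. The reversed statement holds for $c\le A_*-\varepsilon$.*
3. *Fix $\ell>0$, and let the threshold depend on $\ell$. If $|A-A_*|\le3\varepsilon$ on two circles at distance at most $2\ell$, then $A\in I$ between them.*

*Proof:* For part 1, apply the divergence theorem on the side of $\{x=x_c\}$ that does not meet $\partial\Sigma_R$. This gives $\mathcal J(c)\le2\pi k+m\int_{\mathbb R^2}|\operatorname{div}E[x_c]|$. Now integrate over $c\in I$.

For part 2, apply the divergence theorem to the set $\{A<c\}$ between the two circles. By (4),
$$0\le\mathcal J(c)=2\pi\big(k-m\kappa(c)\big)+O(e^{-\delta\tau_0}).$$
This is impossible, because $\kappa$ is increasing and $m\kappa(A_*)=k$.

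For part 3, let $c>A_*+3\varepsilon$ and let $U_c$ be the part of $\{A>c\}$ between the circles. Its boundary satisfies $\mathcal J(c)\le Ke^{-\delta\tau_0}|U_c|$. The argument of Lemma 6.4 gives $A\le A_*+3\varepsilon+Ke^{-\delta\tau_0}$. The lower bound is similar. $\Box$

Call a circle *good* if the oscillation of $\hat A$ on it is less than $\varepsilon$. By part 1, the values of $\tau$ for which the circle is not good have bounded measure. Fix $\ell$ to be $100$ times this bound. Let $\Phi(x)$ be the mean of $\hat A-A_*$ over $\tau_0\le\tau\le\tau_0+\ell$.

**Proposition 6.8.** *For any covering data and any $|t|\le\varepsilon/2$, there is a unique entire solution $x^t$ with $\Phi(x^t)=t$. It is increasing in $t$, and continuous in $t$ and in the branch values. The convergence $A\to A_*$ is uniform in $t$ and in the data. Moreover $A-A_*=O(e^{-\delta'\tau})$ with all derivatives, for some $\delta'>0$.*

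*Proof:* *Existence.* Consider the solutions of Lemma 6.7. If $\sigma=A_*+3\varepsilon$, part 2 forces $A>A_*+\varepsilon$ on every good circle, so $\Phi>\varepsilon/2$. Similarly $\Phi<-\varepsilon/2$ if $\sigma=A_*-3\varepsilon$. Hence we can choose $\sigma$ with $\Phi=t$.

By part 2, there cannot be both a circle with $A>A_*+\varepsilon$ and a circle with $A<A_*-\varepsilon$. Since $|t|\le\varepsilon/2$, some good circle in $\tau_0\le\tau\le\tau_0+\ell$ must therefore meet the set $|A-A_*|\le\varepsilon$. On that circle $|A-A_*|<2\varepsilon$.

Part 2 now gives $|A-A_*|<3\varepsilon$ on all later good circles, and part 3 gives $A\in I$ for $\tau\ge\tau_0+\ell$. By Lemma 6.4 we can let $R\to\infty$. We obtain a solution on $\Sigma$ with the same bounds.

*Convergence.* Take any sequence of solutions with these bounds, and translate them by amounts tending to infinity. A subsequence converges to a solution of the limit equation on the whole cylinder, with values in $I$, finite energy and flux $2\pi k$.

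The translates of this limit towards either end converge to constants $c$ with $m\kappa(c)=k$, that is, to $A_*$. By the maximum principle the limit is identically $A_*$. This proves that $A\to A_*$ uniformly.

*Uniqueness.* By Lemma 6.5, distinct entire solutions are strictly ordered. Since $A$ lies in the interior of $I$ on one of the circles used to define $\Phi$, no other entire solution has the same value of $\Phi$. Monotonicity and continuity follow.

*Rate.* Let $v=A-A_*$ and $S(\tau)=\sup_{\tau'\ge\tau}|v|$. We claim that for some $n$,
$$S(\tau+n)\le\tfrac12S(\tau)+ne^{-\delta\tau}\qquad\text{for all }\tau\ge\tau_0+\ell .$$
Otherwise, normalized translates of $v$ converge to a bounded nonzero solution $v_\infty$ of the linearization of the limit equation at $A_*$. It is defined on the whole cylinder and has zero flux.

This linear equation is translation invariant, and the constant $1$ solves it with flux $2\pi m\kappa'(A_*)\ne0$. The difference between $v_\infty$ and a translate cannot have a positive supremum. If it did, we could translate and pass to a limit in which the supremum is attained. The difference would then be a positive constant, contradicting boundedness.

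So $v_\infty$ is independent of $\tau$, and hence constant by the maximum principle. Its flux is zero, so $v_\infty=0$. This contradiction proves the claim, and iterating the claim gives exponential decay. $\Box$

*Proof of Theorem 6.1(a):* Take for $\Sigma\to\mathbb R^2=\mathbb C$ a generic polynomial of degree $m$. Choose any $j_s$ in the allowed range with sum $k$. This is possible because $\sum p_l=p+q$.

Since $\Sigma$ is simply connected, all periods of $\theta$ lie in $2\pi\mathbb Z$. So an entire solution defines a proper $J$-holomorphic map $f:\Sigma\to N$. Let $L\subset X$ be the corresponding 3-fold.

By (2) and Proposition 6.8, the tangent planes of $L$ contain the radial direction up to an error $O(r^{-\delta''})$, with derivatives, for some $\delta''>0$. Hence $L$ is asymptotic at a rate less than $2$ to a cone with $A=A_*$. After a rotation by $Y$, this cone is $C$.

As $k$ and $m$ are coprime, $f$ is an embedding near infinity. So it has finitely many singular points, and each gives a circle in $L$. $\Box$

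### 6.4 Removing the singularities

Suppose that $(k,m)$ is admissible for the charges of the chosen level. Distribute each $k_l$ among the $m$ points over $\zeta_l$ so that every $j_s$ is $0$ or $p_l$, with at most one exception, which equals $1$ or $p_l-1$. By Lemma 6.3, $L$ is smooth and embedded near the monopole orbits.

If $m=1$, then $f$ is a section and we are done. Assume from now on that $m\ge2$.

We vary the $m-1$ branch values, the parameter $|t|<\varepsilon/4$, and the rotation by $Y$. This gives a continuous family $\mathcal M$ of distinct maps $f$, parametrized by an open subset of $\mathbb R^{2m}$. We may shrink $\mathcal M$ freely.

We need one estimate. Let $x=x^t$, and let $x'$ be an entire solution for data that agree with those of $x$ outside a union $D$ of small discs about ramification points. Let $\mathcal K$ be a compact set containing no point over the $\zeta_l$. Then
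$$\sup_{\mathcal K\setminus D}|x'-x|\le K\sup_{\partial D}|x'-x|, \tag{5}$$
provided the right side is small. The constant is independent of the size of the discs.

To see this, note that for $t'>t$ the function $x^{t'}-x^t$ is a positive solution of a linear equation. Near a ramification point over $\zeta_0$, the coefficients of this equation are bounded in the coordinate $(\zeta-\zeta_0)^{1/2}$. By Harnack's inequality, $x^{t'}-x^t$ is comparable to a constant on $\mathcal K\cup D$. Choose $t'$ so that it dominates $|x'-x|$ on $\partial D$, and apply Lemma 6.5 outside $D$. The lower bound is obtained with $t'<t$.

**Lemma 6.9.** *The immersions form an open dense subset of $\mathcal M$.*

*Proof:* The differential $df$ can vanish only at a ramification point, and this is a closed condition. Suppose that it vanishes at the point over the branch value $\zeta_0$, for all $\zeta_0$ in an open set, with the other parameters fixed. Then $x$ is locally uniformly Lipschitz at that point as a function of $\zeta$.

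Move $\zeta_0$ by a distance $d$, and let $v$ be the resulting change in $x$. It is defined off the disc of radius $2d$ about the ramification point, and its oscillation on the boundary of that disc is $O(d)$.

The function $v$ has a zero on every small loop $|\zeta-\zeta_0|=\rho\ge2d$ about that point. Otherwise Lemma 6.5 would show that the two solutions have different values of $\Phi$. Thus $v=O(d)$ on the innermost loop, and by (5) also outside it.

As $d\to0$, any limit of $v/d$ is a bounded solution of the linearized equation. It extends continuously over the ramification point. It vanishes there, because it has a zero on every small loop. Applying (5) on a small fixed loop now gives $v=o(d)$ on compact sets.

So, away from the ramification point, $x$ has zero derivative with respect to $\zeta_0$ and is independent of it. By unique continuation the curve itself is independent of $\zeta_0$, up to rotation. This is absurd, since $\zeta_0$ is one of its branch values. $\Box$

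Shrink $\mathcal M$ so that it consists of immersions. Let $f\ne f'$ be close members. Over a compact subset of $\Sigma$ that avoids the points mapped to monopoles, $f'$ is a normal graph over $f$, given by a section $\chi$. Away from the ramification points we use the fibres of $\pi$ as normals, so that $\chi=(x'-x,\theta'-\theta)$.

**Lemma 6.10.** *The section $\chi$ has at most $m-1$ zeros, counted with multiplicity.*

*Proof:* The zeros are isolated and of positive index, so they persist under a small rotation of $f'$. By Proposition 6.8 and Lemma 4.2, the difference of angles has a limit at infinity and at each point mapped to a monopole. After a small rotation we may assume that these limits are nonzero.

On a sufficiently large compact domain, $\chi$ therefore has the same boundary winding as the normal component of $Y$. That component vanishes exactly at the $m-1$ ramification points, with index one. $\Box$

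**Lemma 6.11.** *Some member of $\mathcal M$ has only transverse double points. They do not lie over any $\zeta_l$, and neither of their branches is ramified.*

*Proof:* The total intersection multiplicity of the pairs $s\ne s'$ with $f(s)=f(s')$ is locally constant on $\mathcal M$. Shrink $\mathcal M$ about a member for which the number of such pairs is maximal. Then each pair moves continuously, with constant multiplicity. It is enough to show that none of the four degeneracies below can hold on an open subset of $\mathcal M$.

A continuous map from an open subset of $\mathbb R^{2m}$ to $\mathbb R^{2m-2}$ is not injective near any point. So we can find arbitrarily close members $f\ne f'$ that agree in $2m-2$ prescribed continuous real quantities. Agreement of the sections at a fixed ordinary point of $\Sigma$ uses two quantities and gives one zero of $\chi$. In each case we produce $m$ zeros, contradicting Lemma 6.10.

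*A double point over $\zeta_l$.* Require its position in the fibre to agree. This uses two quantities and gives two zeros. Add $m-2$ ordinary points.

*A triple point.* Here $m\ge3$. Require its position in $N$ to agree. This uses four quantities and gives three zeros. Add $m-3$ ordinary points.

*A double point with a ramified branch.* Again $m\ge3$, and we require its position to agree. The ramified branches of $f$ and $f'$ are both tangent to the fibre, so they give a double zero. The other branch gives a third zero. Add $m-3$ ordinary points.

*A tangency of two unramified branches.* Let it occur at the points $s_1,s_2$ for a member $f_0$. Take pairs $f\neq f'$ tending to $f_0$ which agree at $s_1$ and at $m-2$ further ordinary points.

Let $h$ be the supremum of $|\chi|$ on a compact connected set that contains all these points and discs about the ramification points. By (5), interior estimates and Proposition 4.1, we have $|\chi|\le Kh$ on a neighbourhood of this set. So $\chi/h$ subconverges smoothly to a nonzero solution $\chi_\infty$ of a linear Cauchy–Riemann equation. Its zeros are isolated and of positive index.

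Let $\Delta$ and $\Delta'$ be the differences of the two sheets of $f$ and of $f'$, and let $\zeta_1,\zeta_1'$ be their points of tangency. Then $\Delta'-\Delta=O(h)$ in $C^1$, so $d\Delta(\zeta_1')=O(h)$. Since the order of tangency is constant,
$$|\Delta(\zeta_1')|\le K\,|\zeta_1'-\zeta_1|\,|d\Delta(\zeta_1')|=o(h).$$
As $\Delta'(\zeta_1')=0$, this gives $\chi_\infty(s_2)=\chi_\infty(s_1)=0$. So $\chi$ eventually has $m$ zeros. $\Box$

It remains to replace the double points by handles.

**Proposition 6.12.** *There is an embedded $J$-holomorphic curve in $N$ whose corresponding 3-fold is a smoothing of $C$.*

*Proof:* Take $f$ as in Lemma 6.11. Increase $\tau_0$ so that the double points lie in $\tau<\tau_0$, and so that our solution is $x^t$ with $|t|<\varepsilon/4$.

Let the $n$-th double point lie over $c_n$. Write its two sheets as $(x_1,\theta_1)$ and $(x_2,\theta_2)$ over the disc $D_n$ of radius $2\varrho$ about $c_n$, with $\theta_1(c_n)=\theta_2(c_n)$. Take $\varrho$ so small that these sheets contain no special point or other double point, and meet only over $c_n$. We also require that $x_2$ lies between the values of $x^{t-\varepsilon/4}$ and $x^{t+\varepsilon/4}$ on the first sheet. We call the restrictions of the $x^{t'}$ to the first sheet *barriers*.

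*The new covers.* Choose points $e_n$ with $|e_n-c_n|\le\varrho$, and a small $\rho>0$. Cut both sheets along the segment $[e_n-\rho,e_n+\rho]$ and reglue them crosswise. This defines new covering data. Let $x_{e,\rho}$ be the entire solution with $\Phi=t$.

Let $\rho\to0$ while $e$ converges. By the bounds already proved, $x_{e,\rho}$ subconverges to a bounded solution on $\Sigma$ with additional punctures over the $e_n$, near which it has finite energy. Finite energy forces the flux at these punctures to vanish. By uniqueness, the limit is $x^t$.

Each handle introduces two new periods of $\theta$. Let $\alpha_n$ be the outward flux through $\partial D_n$ on the first sheet. Let $\beta_n$ be the period along a loop which passes once through the handle and is fixed outside it. We subtract from $\beta_n$ the integer multiple of $2\pi$ given by the same loop on the nodal curve. It suffices to make all the $\alpha_n$ and $\beta_n$ vanish.

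*Two limits.* We claim the following, along any sequence with $\rho\to0$ and $e$ convergent.

(i) If $(x_1-x_2)(e_n)\ne0$ in the limit, then $\alpha_n$ eventually has the sign of this number.

(ii) If $\alpha_n=0$ along the sequence, then $(x_1-x_2)(e_n)=0$ in the limit, and $\beta_n\to(\theta_2-\theta_1)(e_n)$.

For (i), choose a barrier passing strictly between the two values. Apply part 3 of Lemma 6.5 to the neck over a small fixed disc about $e_n$. This also proves the first assertion of (ii).

For the second assertion, note that $\theta$ is single-valued on that neck. By Lemma 6.5, $x_{e,\rho}$ is squeezed there between two nearby barriers. On each boundary circle, $\theta$ is nearly constant.

Suppose that at some point of the neck, $\theta$ is far from both of these constants. Take the barrier section through that point, rotated as necessary. Its angle differs from $\theta$ everywhere on both boundary circles, so its intersection number with the neck is zero. But the two curves meet, contradicting positivity of intersections.

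Hence all values of $\theta$ on the neck are close to one of the two constants. By connectedness, the constants are close to each other. So the neck has small diameter in $N$, and its contribution to $\beta_n$ tends to zero as the disc shrinks. This proves (ii).

*Solving for the periods.* Consider the continuous map $e\mapsto(\alpha_n,\beta_n)_n$ on the product of the discs $|e_n-c_n|\le\varrho$, for small $\rho$.

On the face $|e_n-c_n|=\varrho$, statement (ii) shows that $\beta_n$ has the same nonzero sign as $(\theta_2-\theta_1)(e_n)$ wherever $\alpha_n=0$. So we can deform every $\beta_n$ linearly to $(\theta_2-\theta_1)(e_n)$ without creating zeros on the boundary. By (i), we can then deform every $\alpha_n$ linearly to $(x_1-x_2)(e_n)$.

The resulting map has degree $\pm1$, because the double points are transverse. Therefore the periods vanish for some $e$. By (ii), these points satisfy $e_n\to c_n$ as $\rho\to0$.

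*Embeddedness.* Away from the handles, the new curves converge smoothly to $f$, and they are uniformly conical at infinity. So for small $\rho$ they have no singularities there. Over $D_n$, the handle is uniformly close to the two original sheets, and so misses the rest of the curve.

Over $D_n$, consider the square of the difference of the two values of $x+i\theta$. This is a continuous function on $D_n$. Its boundary winding number is $2$, with the orientation that makes intersections positive.

A double point contributes at least $2$ to this number. A ramification point contributes at least $1$, with equality only if the curve is immersed there. There are two ramification points, so the handle is embedded.

As in the proof of part (a), the corresponding 3-fold is asymptotic to $C$ after a rotation. $\Box$

This proves that the condition in Theorem 6.1(b) is sufficient.

### 6.5 The obstruction

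We now prove that the condition is necessary. It always holds for $q=0$, so let $q>0$. Let $L$ be the noncompact component of an invariant smoothing. It lies in a level $\nu=a$.

Suppose first that this level contains no fixed point of $G$. The curve $L/G$ meets the fibres of $\pi$ positively, so it is a branched cover of the plane. Comparing with $C$ at infinity, we see that its degree is $m$ and its total flux is $2\pi k$.

The flux is the sum of the local fluxes of Lemma 4.2. If two monopoles lie on the same fibre, their contributions are added. Let $k_l$ be the total contribution of $P_l$. Then $k=\sum k_l$ and $0\le k_l\le mp_l$.

A point passing above or below $P_l$ contributes a multiple of $p_l$. Since $L$ is embedded, at most one point passes through $P_l$, and there the lift is a smooth disc. This disc is transverse to at least one of $D_+$ and $D_-$. So $n_+=1$ or $n_-=1$, and $k_l\equiv0$ or $\pm1\pmod{p_l}$.

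Now suppose that the level contains a fixed point of $G$. All weights of $G$ at that point are nonzero. A circle acting on $\mathbb R^3$ always fixes a line, so $L$ does not pass through the point. We may therefore treat the point as a monopole that the curve avoids. Its charge, defined as the flux of (1) divided by $-2\pi$, is the sum of the charges that merge into it from a nearby level. The same count applies.

In every case, splitting charges shows that $(k,m)$ is admissible for $(p,q)$, or for $(q,p-q,q)$ when $X=\hat Q_-$. This completes the proof of Theorem 6.1. $\Box$

## 7. Concluding remarks

*Remark:* The cones in part 2 of Corollary 6.2 have $A_*=0$, and are among those of Example 3. They therefore have immersed fillings, in which several sheets cross along a circle. The obstruction is to embeddedness.

*Remark:* Our smoothings have some rate $\lambda<2$. We do not claim that the rate can be made $\le0$.

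Two questions remain open. The first is whether the non-admissible cones have smoothings that break the symmetry. In $\mathbb C^3$ these would have positive rate, and Theorem 6.1(a) suggests looking for them by desingularizing along circles. The second is whether every special Lagrangian cone in $\mathbb C^3$ with smooth link has a smoothing. Our method relies on positivity of intersections in the quotient, and does not apply without symmetry.

## References

[An] H. Anciaux, Special Lagrangian submanifolds in the complex sphere, *Ann. Fac. Sci. Toulouse Math.* 16 (2007).

[CO] P. Candelas, X. de la Ossa, Comments on conifolds, *Nuclear Phys. B* 342 (1990).

[CU] I. Castro, F. Urbano, New examples of minimal Lagrangian tori in the complex projective plane, *Manuscripta Math.* 85 (1994).

[Ch] Y.-M. Chan, Simultaneous desingularizations of Calabi–Yau and special Lagrangian 3-folds with conical singularities, arXiv:math/0606399.

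[CH] R. Conlon, H.-J. Hein, Asymptotically conical Calabi–Yau manifolds, I, *Duke Math. J.* 162 (2013).

[DG] B. Dimler, F. Gaia, Special Lagrangians with multiple isolated singularities, arXiv:2607.26302.

[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 2001.

[Gr] M. Gross, Examples of special Lagrangian fibrations, in *Symplectic Geometry and Mirror Symmetry*, World Scientific, 2001.

[HS] R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, *J. Reine Angew. Math.* 362 (1985).

[HL] R. Harvey, H. B. Lawson, Calibrated geometries, *Acta Math.* 148 (1982).

[HaS] K. Hashimoto, T. Sakai, Cohomogeneity one special Lagrangian submanifolds in the cotangent bundle of the sphere, *Tohoku Math. J.* 64 (2012).

[H1] M. Haskins, Special Lagrangian cones, *Amer. J. Math.* 126 (2004).

[H2] M. Haskins, The geometric complexity of special Lagrangian $T^2$-cones, *Invent. Math.* 157 (2004).

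[HK] M. Haskins, N. Kapouleas, Special Lagrangian cones with higher genus links, *Invent. Math.* 167 (2007).

[HP] M. Haskins, T. Pacini, Obstructions to special Lagrangian desingularizations and the Lagrangian prescribed boundary problem, *Geom. Topol.* 10 (2006).

[HLS] H. Hofer, V. Lizan, J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, *J. Geom. Anal.* 7 (1997).

[HsL] W.-Y. Hsiang, H. B. Lawson, Minimal submanifolds of low cohomogeneity, *J. Differential Geom.* 5 (1971).

[Im] Y. Imagi, Surjectivity of a gluing construction in special Lagrangian geometry, *Comm. Anal. Geom.* 25 (2017).

[IM1] M. Ionel, M. Min-Oo, Cohomogeneity one special Lagrangian submanifolds in the deformed conifold, arXiv:math/0504557.

[IM2] M. Ionel, M. Min-Oo, Cohomogeneity one special Lagrangian 3-folds in the deformed and the resolved conifolds, *Illinois J. Math.* 52 (2008).

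[J1] D. Joyce, Special Lagrangian $m$-folds in $\mathbb C^m$ with symmetries, *Duke Math. J.* 115 (2002).

[J2] D. Joyce, Ruled special Lagrangian 3-folds in $\mathbb C^3$, *Proc. London Math. Soc.* 85 (2002).

[J3] D. Joyce, $U(1)$-invariant special Lagrangian 3-folds. I. Nonsingular solutions, *Adv. Math.* 192 (2005).

[J4] D. Joyce, Special Lagrangian submanifolds with isolated conical singularities. V, *J. Differential Geom.* 63 (2003).

[KM] S. Karigiannis, M. Min-Oo, Calibrated subbundles in noncompact manifolds of special holonomy, *Ann. Global Anal. Geom.* 28 (2005).

[MS] D. McDuff, D. Salamon, *$J$-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.

[MW] M. Micallef, B. White, The structure of branch points in minimal surfaces and in pseudoholomorphic curves, *Ann. of Math.* 141 (1995).

[Ot] T. Otsuki, Minimal hypersurfaces in a Riemannian manifold of constant curvature, *Amer. J. Math.* 92 (1970).

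[St] M. Stenzel, Ricci-flat metrics on the complexification of a compact rank one symmetric space, *Manuscripta Math.* 80 (1993).

[Ta] G. Talenti, Elliptic equations and rearrangements, *Ann. Scuola Norm. Sup. Pisa* 3 (1976).

[Ye] G. Ye, Special Lagrangians with cylindrical tangent cones, arXiv:2604.21114.
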